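\documentclass[11pt]{amsart}
\usepackage{amssymb,esint,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\UU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\mm}{\mathfrak m}

\title[Boltzmann equation without cut-off]{The mass density controls the regularity of the inhomogeneous Boltzmann equation for hard potentials without cut-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how a smooth solution of the inhomogeneous Boltzmann equation without angular cut-off can break down on the torus. We treat hard potentials with $\gamma+2s<4/3$, a range which contains all the inverse power laws of hard potential type. We prove that no singularity forms as long as the mass density belongs to $L^q_{t,x}$, for a finite exponent $q$. The data may be large and contain vacuum, and nothing is assumed on the local energy, temperature or entropy. Earlier hydrodynamic criteria for this equation required at least pointwise bounds on both the mass and the energy densities. If the bound on the density is uniform in time and the collision frequency is bounded below, the solution converges to equilibrium, exponentially fast when $s<1/2$. The proof rests on an averaging estimate and a level set argument which need no ellipticity constant for the collision operator.
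\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model}
This paper is about the formation of singularities for the Boltzmann equation
\begin{equation}\label{eq:Bol}
\partial_t f+v\cdot\nabla_x f=Q(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
where $f=f(t,x,v)\ge0$, $x\in\T^3=\R^3/\mathbb Z^3$ and $v\in\R^3$. The collision operator is
$$
Q(F,G)(v)=\int_{\R^3\times\mathbb S^2}B(v-v_*,\sigma)\big(F(v'_*)G(v')-F(v_*)G(v)\big)\,d\sigma\,dv_*,
$$
$$
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
$$
Let $\theta$ be the angle between $v-v_*$ and $\sigma$. Our standing assumptions on the kernel are the following.
\begin{itemize}[leftmargin=*]
\item We have $B=|v-v_*|^\gamma\, b(\cos\theta)$ with $\gamma\in(0,1)$.
\item The function $b$ vanishes for $\theta>\pi/2$, is smooth for $\theta\in(0,\pi/2]$, and there are $s\in(0,1)$ and $c_b>0$ such that
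$$
c_b\,\theta^{-1-2s}\le\sin\theta\; b(\cos\theta)\le c_b^{-1}\theta^{-1-2s},\qquad 0<\theta\le\pi/2.
$$
\end{itemize}
A repulsive potential $r^{-(p-1)}$ gives $s=1/(p-1)$ and $\gamma=(p-5)/(p-1)$. The hard potentials are those with $p>5$, and all of them satisfy $\gamma+2s<1$.

The total mass, momentum and energy are conserved. The two local quantities appearing in our results are the mass density and the collision frequency,
$$
\rho(t,x):=\int_{\R^3}f(t,x,w)\,dw,\qquad \nu_f(t,x,v):=\int_{\R^3}f(t,x,w)\,|v-w|^\gamma\,dw .
$$

\subsection{Notations and function spaces}
We write $\la v\ra=(1+|v|^2)^{1/2}$, $B_L=\{|v|<L\}$ and $q'=q/(q-1)$. The symbol $\fint$ denotes a mean value. The inequality $X\lesssim Y$ means $X\le CY$, and the dependence of $C$ is specified in each section. We let $\Gamma_r$ be the centered Gaussian on $\R^3$ with covariance $r^2\mathrm{Id}$; convolutions act in $v$. The Fourier variables of $x$ and $v$ are $\xi\in2\pi\mathbb Z^3$ and $\eta\in\R^3$.

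A \emph{smooth solution} on a time interval $I$ is a nonnegative $C^\infty$ solution of \eqref{eq:Bol} such that $\la v\ra^j\partial f$ is bounded on $I'\times\T^3\times\R^3$ for every $j$, every derivative $\partial$ of any order $\ge 0$ and every compact $I'\subset I$. No uniformity is assumed near an endpoint that does not belong to $I$.

\subsection{Continuation and convergence to equilibrium}
Our main result says that a singularity can only be a concentration of mass.

\begin{theo}\label{main1}
Assume $\gamma+2s<4/3$. There is a finite exponent $q=q(\gamma,s)$ with the following property. Let $T<\infty$ and let $f\not\equiv0$ be a smooth solution on $[0,T)$ such that
\begin{equation}\label{eq:crit}
\int_0^T\!\!\int_{\T^3}\rho(t,x)^q\,dx\,dt<\infty .
\end{equation}
Then $f$ extends to a smooth solution on $[0,T]$, and $\inf_x\rho(T,x)>0$.
\end{theo}

The function $f(T)$ is then an admissible datum for the local existence theorem of Li, Li and Xu \cite[Theorem 1.3]{LLX}, so that the solution continues beyond $T$ in their class. Moreover, $\|\rho\|_{L^q_x}^q\le\|\rho\|_{L^1_x}\|\rho\|_{L^\infty_x}^{q-1}$. Hence, at a singular time $T$, the density blows up at an algebraic rate:
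$$
\limsup_{t\to T}\,(T-t)^{\vartheta}\,\|\rho(t)\|_{L^\infty_x}=\infty\qquad\text{for every }\vartheta<1/(q-1).
$$

Our second result is an H-theorem which assumes no upper bound on the local energy. We set $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$.

\begin{theo}\label{main2}
Assume $\gamma+2s<4/3$ and let $q$ be as above. Let $f$ be a smooth solution on $[0,\infty)$ with the same mass, momentum and energy as $\mu$, and suppose that
$$
\sup_{t\ge0}\|\rho\|_{L^q((t,t+1)\times\T^3)}<\infty,\qquad \inf_{t,x,v}\nu_f>0 .
$$
Then for every $j$ and every derivative $\partial$ in $(x,v)$, the norm $\|\la v\ra^j\partial(f(t)-\mu)\|_{L^\infty}$ decays faster than any power of $t$. It decays exponentially if $s<1/2$.
\end{theo}

Let us place these statements in the literature. For large data, the known global solutions are the renormalized solutions of Alexandre and Villani \cite{AV}. Near equilibrium, H\'erau, Tonon and Tristani \cite{HTT} constructed global solutions with polynomial tails and proved their exponential stability for $s<1/2$; see \cite{AMSY1} for strong singularities. They observed that their theorem, together with that of Desvillettes and Villani \cite{DV}, gives an exponential H-theorem for large solutions, provided that regularity and moment bounds are known. The remaining question is which quantities must be controlled in order to have such bounds.

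Imbert and Silvestre \cite{IS}, building on \cite{Sil,IMS,ISH}, proved that pointwise upper bounds on the mass, energy and entropy densities and a lower bound on the mass density are enough. They asked whether these conditions can be weakened. Henderson, Snelson and Tarfulea \cite{HST} showed that on a finite time interval the pointwise bounds on the mass and energy densities suffice. This is the result closest to Theorem \ref{main1}, and we use it in our proof. Fern\'andez-Real, Ros-Oton and Weidner \cite{FRW} replaced the entropy bound by a lower bound on the pressure and a pointwise bound on a higher moment. Criteria involving norms of $f$ itself were obtained by He and Jiang \cite{HJ} and by Golding, Henderson and Silvestre \cite{GHS}. We refer to \cite{HST2} for soft potentials and to \cite{HJKLP} for the equation with cut-off. Singular solutions have been constructed for the Landau and cut-off Boltzmann equations with very hard potentials, outside the physical range \cite{BCG,JSWZZ}.

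Theorem \ref{main1} removes the energy density from the criterion of \cite{HST}, and it does not require the mass density to be bounded. In particular, the temperature cannot blow up while the density stays bounded. To our knowledge, this is the first criterion for the equation without cut-off that involves the density only. It is a kinetic counterpart of the criterion of Sun, Wang and Zhang \cite{SWZ} for the barotropic Navier--Stokes system.

The results have three limitations. They remain conditional, since we do not exclude a concentration of mass. The exponent $q$ can be computed from the proof, but it is large and we do not expect it to be optimal. Finally, we have not been able to remove the lower bound on $\nu_f$ from Theorem \ref{main2}.

\subsection{Pointwise upper bound}
Both theorems come from an a priori estimate which is valid for all $\gamma,s\in(0,1)$.

\begin{theo}\label{main3}
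Let $n>\frac32(\gamma+2s)$. There are $q=q(\gamma,s,n)<\infty$ and $k_0$ such that the following holds for $k\ge k_0$ and $T<\infty$. If $f$ is a smooth solution on $[0,T)$ and
\begin{equation}\label{eq:hyp}
\|\rho\|_{L^q((0,T)\times\T^3)}\le K,\qquad \sup_{t<T}\int_{\T^3\times\R^3}f\,|v|^n\,dx\,dv\le K,
\end{equation}
then $f\le C\la v\ra^{-k}$ on $[0,T)\times\T^3\times\R^3$. The constant $C$ depends only on the kernel, $n$, $k$, $T$, $K$ and $\|\la v\ra^kf_0\|_{L^\infty}$.
\end{theo}

The moment in \eqref{eq:hyp} is integrated in $x$. When $\gamma+2s<4/3$ we take $n=2$, and it is the conserved energy. When $4/3\le\gamma+2s\le2$, Theorems \ref{main1} and \ref{main2} remain true, with the same proofs, for solutions having a bounded moment of order $n>\frac32(\gamma+2s)$.

\subsection{Strategy of the proof}
A region of unit density and temperature $R^2$ produces faster particles at rate $R^\gamma$. Because $\gamma>0$, estimates made at a fixed point $x$ are superlinear and do not close. On the other hand, the conservation of energy confines such a region to a volume $R^{-2}$, and fast particles should cross it too quickly to be affected. One would like to prove this by hypoellipticity, but \eqref{eq:crit} provides no ellipticity constant. We proceed as follows.
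\begin{itemize}[leftmargin=*]
\item We compare $f$ with a barrier which is flat for $|v|\lesssim R$ and has a polynomial tail. The excess of $f$ over the barrier is a subsolution of a linear equation with a source. The computation (Lemma \ref{lem:barrier}) is of Povzner type and follows ideas of \cite{IMS,GHS}.
\item The source and the dissipation are both linear in the distribution $f(w)\,dw$ of collision partners. We compare them for each $w$ separately (Lemma \ref{lem:nash}). This leaves only velocity averages to estimate, and it allows the dissipation to vanish.
\item We estimate these averages by duality with a fractional Kolmogorov equation of order $a$ slightly larger than $s$, that is about half the order of $Q$ (Proposition \ref{prop:aver}). Only upper bounds on $Q$ are used. The gain is a power of $R^{\gamma/2+a}\cdot R^{-2/3}$, which explains the threshold $4/3$.
\end{itemize}
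We conclude with Stampacchia's version \cite{Sta} of the De Giorgi method. Averaging lemmas go back to \cite{GLPS}; see also \cite{Bou}. The use of averaging lemmas or of Kolmogorov equations in level set arguments comes from \cite{PP,GIMV,ISH}, and level sets with polynomial weights were used for \eqref{eq:Bol} in \cite{AMSY2}. In those works the diffusion in velocity is bounded below.

\subsection{Outline of the paper}
Section \ref{sec:prelim} contains the estimates on the collision operator and Section \ref{sec:aver} the averaging estimate. Theorem \ref{main3} is proved in Section \ref{sec:bound}, and Theorems \ref{main1} and \ref{main2} in Section \ref{sec:end}.

\section{Preliminaries on the Boltzmann collision operator}\label{sec:prelim}

In this section the functions depend on the velocity only. The constants depend on the kernel, and on $k$ or $a$ when these parameters appear.

\subsection{A representation of the operator}
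Fix $w\in\R^3$, which plays the role of $v_*$, and write $v=w+r\omega$ with $r=|v-w|$. Let $\alpha=\theta/2\in(0,\pi/4]$, let $e$ run over the circle of unit vectors orthogonal to $\omega$, and put $\omega'=\cos\alpha\,\omega+\sin\alpha\,e$. Then $v'=w+r\cos\alpha\,\omega'$, and integration against $b(\cos\theta)\,d\sigma$ becomes $\int\beta(\alpha)\,d\alpha\fint de$, where
$$
\beta(\alpha):=4\pi\sin(2\alpha)\,b(\cos2\alpha)\approx\alpha^{-1-2s}.
$$
If $\omega$ is uniformly distributed, then $(\omega,\omega')$ is uniformly distributed among the pairs at angular distance $\alpha$. Exchanging $\omega$ and $\omega'$ and dilating $r$, we get
\begin{equation}\label{eq:cov}
\int\!\!\fint H(v,v')\,r^\gamma\,de\,dv=\cos^{-3-\gamma}\alpha\int\!\!\fint H(v+r\tan\alpha\,e,\,v)\,r^\gamma\,de\,dv .
\end{equation}
We apply this in the weak form
$$
\int Q(F,G)\Psi\,dv=\int B\,F(v_*)G(v)\big(\Psi(v')-\Psi(v)\big)\,d\sigma\,dv_*\,dv .
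$$
With $\tilde\beta:=\beta\cos^{-3-\gamma}\alpha$ and $c_0:=\int(\tilde\beta-\beta)\,d\alpha\in(0,\infty)$, we obtain
\begin{equation}\label{eq:split}
Q(F,G)=\LL_FG+c_0\,\nu_F\,G,\qquad \LL_FG:=\int_{\R^3} F(w)\,L_wG\,dw,
\end{equation}
$$
L_wG(v):=r^\gamma\int_0^{\pi/4}\tilde\beta(\alpha)\fint\big(G(v+r\tan\alpha\,e)-G(v)\big)\,de\,d\alpha .
$$
This is a form of the Carleman representation and of the cancellation lemma \cite{ADVW,Sil}. A superscript $\tau>0$ indicates that the integrals in $\alpha$ are restricted to $\alpha>\tau$.

\subsection{Estimate at a contact point}
The next lemma shows that, in the tail of a polynomial barrier, slow partners contribute with a good sign.

\begin{lem}\label{lem:barrier}
There are $k_1$ and $\tau_0>0$ such that for each $k\ge k_1$ there is $\zeta\in(0,1/8)$ with the following property. Let $A,R>0$, $\phi=A\la\cdot/R\ra^{-k}$, $0\le F\le2\phi$ and $G=\min(F,\phi)$. If $G(v)=\phi(v)$ and $\tau\le\tau_0$, then
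$$
\LL^\tau_FG(v)+(2c_0+1)\,\nu_F(v)\,\phi(v)\lesssim\phi(v)\int F(w)\,|v-w|^\gamma\Big(1+\frac{|w|}R\Big)^{2s}\one_\Sigma(v,w)\,dw,
$$
where $\Sigma:=\{|v|\le R/\zeta\}\cup\{|w|\ge\zeta|v|\}$.
\end{lem}

\begin{proof}
By scaling we take $A=R=1$. Since $\int\tilde\beta\,d\alpha=\infty$, we can choose $\tau_0$ and then $k_1$ such that, for $k\ge k_1$,
\begin{equation}\label{eq:k1}
\int_{\tau_0}^{\pi/4}\tilde\beta\,(1-\cos^k\alpha)\,d\alpha\ge2c_0+3,\qquad\int_0^{\pi/4}\beta\,\sin^{k-3-\gamma}\alpha\,d\alpha\le\frac14 .
\end{equation}
We write $y=v+r\tan\alpha\,e$, and we take $\zeta$ small depending on $k$.

\smallskip\noindent\emph{Step 1. The case $(v,w)\notin\Sigma$.} Here $|v|>1/\zeta$ and $|w|<\zeta|v|$. As $e\cdot v=e\cdot w$, we have $\la y\ra^2/\la v\ra^2=1+\tan^2\alpha+X$ with
$$
X=\frac{2r\,e\cdot w}{\la v\ra^2}\tan\alpha+\Big(\frac{r^2}{\la v\ra^2}-1\Big)\tan^2\alpha,\qquad|X|\le C\zeta\alpha,\qquad\Big|\fint X\,de\Big|\le C\zeta\alpha^2 ,
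$$
where $C$ is absolute. Taylor's formula gives $\fint\phi(y)\,de\le\phi(v)(\cos^k\alpha+C_k\zeta\alpha^2)$, with $C_k$ independent of $\zeta$. By \eqref{eq:k1} and $G\le\phi$, for $\zeta$ small,
\begin{equation}\label{eq:cold}
L^\tau_wG(v)\le-(2c_0+2)\,|v-w|^\gamma\phi(v).
\end{equation}

\smallskip\noindent\emph{Step 2. The case $(v,w)\in\Sigma$.} Let $S=\{y:|y|<\zeta|v|\}$ if $|v|>1/\zeta$, and $S=\emptyset$ otherwise. Then $G\le\phi\one_{S^c}+F\one_S$, and $\phi\lesssim\phi(v)$ on $S^c$. Moreover $|D^2\phi|\lesssim\phi(v)\la v\ra^{-2}$ on the ball of center $v$ and radius $\la v\ra/4$, and $\fint e\,de=0$. Therefore
$$
\fint(\phi\one_{S^c})(y)\,de-\phi(v)\lesssim\phi(v)\min\big(1,r^2\alpha^2/\la v\ra^2\big).
$$
The integral of the right side against $\tilde\beta\,d\alpha$ is $\lesssim\phi(v)(r/\la v\ra)^{2s}\le\phi(v)(1+|w|)^{2s}$. This contribution is admissible, and so is the part of $\nu_F\phi$ coming from $\Sigma$.

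\smallskip\noindent\emph{Step 3. The remaining term.} It is at most
$$
J:=\int F(w)\,r^\gamma\int\tilde\beta\fint (F\one_S)(y)\,de\,d\alpha\,dw ,
$$
and we may assume $|v|>1/\zeta$. The pair $(\omega,e)$ is uniformly distributed among orthonormal pairs. We exchange its two vectors and use $|v-y|=r\tan\alpha$ as radial variable, which gives
$$
J=\int_SF(y)\,|v-y|^\gamma\int\beta\,\sin^{-3-\gamma}\alpha\fint F(w)\,d\bar e\,d\alpha\,dy .
$$
Here $w=v+|v-y|\cot\alpha\,\bar e$ and $\bar e\perp v-y$. Since $|w-y|=|v-y|/\sin\alpha$, we have $|w|\ge(1-2\zeta)|v|/\sin\alpha$. Hence $F(w)\le2|w|^{-k}\le4\phi(v)\sin^k\alpha$ for $\zeta$ small. By \eqref{eq:k1}, $J\le\phi(v)\int_SF(y)|v-y|^\gamma\,dy$. The term $J$ and the part of $(2c_0+1)\nu_F\phi$ coming from $\Sigma^c$ are thus absorbed by the integral of \eqref{eq:cold} against $F(w)\,dw$.
\end{proof}

\subsection{The dissipation produced by a single partner}
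Let $g$ be Lipschitz with compact support. For fixed $w$ we set $\|g\|_w^2:=\int g^2r^\gamma\,dv$ and
$$
d_\alpha(g)^2:=\int\!\!\fint|g(v')-g(v)|^2r^\gamma\,de\,dv,\qquad D_w(g):=\int\beta\,d_\alpha(g)^2\,d\alpha+c_0\|g\|_w^2 .
$$
By \eqref{eq:cov},
\begin{equation}\label{eq:form}
\int\Psi\,L^\tau_wg\,dv=\int_\tau^{\pi/4}\beta\int\!\!\fint\big(g(v)-g(v')\big)\Psi(v')\,r^\gamma\,de\,dv\,d\alpha .
\end{equation}
Take $\Psi=g$, write $2(g(v)-g(v'))g(v')=-(g(v)-g(v'))^2+g(v)^2-g(v')^2$ and use \eqref{eq:cov} again. We find
\begin{equation}\label{eq:ident}
\int g\,L^\tau_wg\,dv=-\tfrac12D^\tau_w(g),
\end{equation}
where $c_0$ is also truncated in $D^\tau_w$. Note that $D_w^\tau(g)$ increases to $D_w(g)$ as $\tau\to0$.

As in \cite{He}, we separate the angular and radial parts of a collision. Take $w=0$ and let $\tilde d_\alpha(g)^2:=\int\fint|g(r\omega')-g(r\omega)|^2r^\gamma\,de\,dv$. We claim that
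\begin{equation}\label{eq:triangle}
\tilde d_\alpha(g)\le2\,d_\alpha(g),\qquad\|g(\cos\alpha\,\cdot)-g\|_0\le3\,d_\alpha(g).
\end{equation}
Indeed, complete $(\omega,\omega')$ into a positively oriented equilateral spherical triangle $(\omega,\omega',\omega'')$. By rotation invariance, $(\omega,\omega'')$ and $(\omega',\omega'')$ are distributed like $(\omega,\omega')$. The first inequality follows by inserting $g(r\cos\alpha\,\omega'')$ between $g(r\omega')$ and $g(r\omega)$. The second one follows by inserting $g(r\omega)$ between $g(r\cos\alpha\,\omega')$ and $g(r\omega')$.

\begin{lem}\label{lem:nash}
Let $g\ge0$, $w\in\R^3$ and $0<\delta\le1/8$. There is a function $E_w\ge0$ such that $\|E_w\|_w^2\lesssim\delta^{2s}D_w(g)$ and, for $r=|v-w|>0$,
$$
g(v)\le E_w(v)+C\delta^{-4}r^{-3}\int_{B(v,3\delta r)}g(y)\,dy .
$$
\end{lem}

\begin{proof}
Take $w=0$ and define
$$
P_1g(r\omega)=\fint_\delta^{2\delta}\!\!\fint g(r\omega')\,de\,d\alpha,\qquad P_2g(v)=\fint_\delta^{2\delta}g(\cos\alpha\,v)\,d\alpha,\qquad E_0=|g-P_1P_2g| .
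$$
The operator $P_1$ is a contraction for $\|\cdot\|_0$. By \eqref{eq:triangle},
$$
\|E_0\|_0\le\|g-P_1g\|_0+\|g-P_2g\|_0\le5\fint_\delta^{2\delta}d_\alpha(g)\,d\alpha\lesssim\delta^sD_0(g)^{1/2}.
$$
Next, $P_1P_2g(v)$ is the mean of $g$ at the points $y=r\cos\alpha_2\,(\cos\alpha_1\,\omega+\sin\alpha_1\,e)$, with $\alpha_1,\alpha_2\in(\delta,2\delta)$. These points lie in $B(v,3\delta r)$, and $dy\approx r^3\delta^2\,d\alpha_1\,d\alpha_2\,de$. The density of this mean is therefore $\lesssim\delta^{-4}r^{-3}$.
\end{proof}

For $a\in(s,1)$ and $L\ge1$ we introduce the symbol
\begin{equation}\label{eq:ell}
\ell(\eta):=L^{\gamma/2}+\Lambda|\eta|^a,\qquad\Lambda:=L^{\gamma/2+a}.
\end{equation}

\begin{lem}\label{lem:bilinear}
If $\Psi\in H^a(\R^3)$ is supported in $B_{2L}$, then, uniformly in $\tau$, $w$ and $L$,
$$
\Big|\int\Psi\,L^\tau_wg\,dv\Big|\lesssim D_w(g)^{1/2}\,(1+|w|/L)^{3/2}\,\|\ell(D_v)\Psi\|_{L^2}.
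$$
\end{lem}

\begin{proof}
We translate by $w$ and dilate by $2L+|w|$. Since $\gamma/2+a<3/2$, it is enough to obtain the bound $D_0(g)^{1/2}\|\Psi\|_{H^a}$ when $w=0$ and $\Psi$ is supported in $B_1$. For such $\Psi$,
$$
\|\Psi(\cos\alpha\,\cdot)-\Psi\|_0\lesssim\alpha^{2a}\|\Psi\|_{H^a},\qquad\tilde d_\alpha(\Psi)\lesssim\alpha^a\|\Psi\|_{H^a}.
$$
Indeed, only the ball $B_2$ contributes. With the integrals restricted to $B_2$, the two bounds are clear on $L^2(\R^3)$ for $a=0$ and on $H^1(\R^3)$ for $a=1$, and we interpolate.

By \eqref{eq:cov} and the symmetry between $\omega$ and $\omega'$, the inner integral in \eqref{eq:form} equals
\begin{align*}
&\int\!\!\fint g(r\omega)\big(\Psi(r\cos\alpha\,\omega')-\Psi(r\omega')\big)r^\gamma\,de\,dv-(\cos^{-3-\gamma}\alpha-1)\int g\Psi\,r^\gamma\,dv\\
&\qquad-\frac12\int\!\!\fint\big(g(r\omega')-g(r\omega)\big)\big(\Psi(r\omega')-\Psi(r\omega)\big)r^\gamma\,de\,dv .
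\end{align*}
By \eqref{eq:triangle}, its modulus is $\lesssim(\alpha^{2a}\|g\|_0+\alpha^ad_\alpha(g))\|\Psi\|_{H^a}$. We integrate against $\beta\,d\alpha$ and use the Cauchy--Schwarz inequality together with $\int\beta\,\alpha^{2a}d\alpha<\infty$.
\end{proof}

\section{An averaging estimate without ellipticity}\label{sec:aver}

In this section $a\in(s,1)$, $q\ge8$, $L\ge1$, $1/L\le r\le L$ and $0<T'\le T$. We put $U:=(0,T')\times\T^3$. The constants depend only on the kernel, $a$, $q$ and $T$.

\subsection{Main result on velocity averages}
The function $F$ below is only assumed to be nonnegative, and it may vanish on any set.

\begin{prop}\label{prop:aver}
Let $F\ge0$ and $\varpi(t,x):=1+\int F(t,x,w)(1+|w|/L)^3\,dw$. Let $g\ge0$ be Lipschitz and compactly supported in $v$, with $g|_{t=0}=0$. Assume that for some $\tau>0$ and $S\ge0$,
$$
\partial_tg+v\cdot\nabla_xg\le\LL^\tau_Fg+S\quad\text{a.e. in }U\times\R^3,
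$$
and set
$$
\UU:=\sup_t\|g(t)\|^2_{L^2_{x,v}}+\int_U\!\int F(w)D_w(g)\,dw+\int_U\!\int\frac{S^2}{\varpi L^\gamma}\,dv .
$$
Let $W:U\to[0,1]$ satisfy $\sup_t\int W\,dx\le\mm$, where $0<\mm\le1$. Then
$$
\int_UW\,\|\Gamma_r*(g\one_{B_L})\|^2_{L^2_v}\lesssim\|\varpi\|_{L^q(U)}\,(L/\mm)^{3/q}\,\big(\mm+z+z^{1+a}\big)\,\UU,
$$
where $z:=r^{-1}(\Lambda\,\mm^{1/3})^{1/(1+a)}$.
\end{prop}

\subsection{The dual Kolmogorov equation}
Since $g$ is only a subsolution, our test functions have to be nonnegative. The next lemma provides them. We write $\|\hat h(\xi)\|$ for the $L^2_{t,v}$ norm of the Fourier coefficient of $h$ in $x$.

\begin{lem}\label{lem:dual}
Let $0\le h\in C_c^\infty(U\times\R^3)$. The problem
$$
-\partial_t\psi-v\cdot\nabla_x\psi+\ell(D_v)\psi=\Gamma_r*h,\qquad\psi|_{t=T'}=0,
$$
has a nonnegative $C^1$ solution. With $z_\xi:=r^{-1}(\Lambda/|\xi|)^{1/(1+a)}$, it satisfies
$$
\|\ell(D_v)\psi\|^2_{L^{2q'}(U;L^2_v)}\lesssim L^{3/q}\Big(\|\hat h(0)\|^2+\sum_{\xi\ne0}|\xi|^{4/q}\big(z_\xi+z_\xi^{1+a}\big)\|\hat h(\xi)\|^2\Big).
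$$
\end{lem}

\begin{proof}
Let $\Phi=\Gamma_r*h$. Taking the Fourier transform in $(x,v)$, we define $\psi$ by
$$
\hat\psi(t,\xi,\eta)=\int_0^{T'-t}\exp\Big(-\int_0^u\ell(\eta-u'\xi)\,du'\Big)\hat\Phi(t+u,\xi,\eta-u\xi)\,du .
$$
This function decays rapidly in $(\xi,\eta)$, so $\psi$ is a $C^1$ solution. The last factor is the Fourier transform of $\Phi(t+u,x+uv,v)\ge0$. The exponential is a positive definite function of $(\xi,\eta)$, because $0<a<1$. Hence $\psi\ge0$.

Fix $\xi\ne0$ and $\eta_0$, and evaluate all functions along the line $u\mapsto(T'-u,\xi,\eta_0+u\xi)$. The equation becomes $\frac d{du}\hat\psi+\ell\hat\psi=\hat\Phi$ with $\hat\psi=0$ at $u=0$. We introduce
$$
Y:=L^{\gamma/2}+\Lambda\max(|\eta|,\eta_*)^a\ge\ell,\qquad\eta_*:=(2|\xi|/\Lambda)^{1/(1+a)} .
$$
It is constant for $|\eta|<\eta_*$. For $|\eta|>\eta_*$ we have $|\frac d{du}Y|\le Y|\xi|/|\eta|\le\frac12\ell Y$. Consequently
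$$
\frac d{du}\big(Y|\hat\psi|\big)+\frac12\ell Y|\hat\psi|\le Y|\hat\Phi| .
$$
With $J_0=\int|\hat\Phi|\,du$ and $J_1=\int Y|\hat\Phi|\,du$, we deduce
$$
\sup_u|\hat\psi|\le J_0,\qquad\sup_u\ell|\hat\psi|\le J_1,\qquad\int\ell^2|\hat\psi|^2\,du\le2J_0J_1 .
$$
Let $M_\xi:=\Lambda^{1/(1+a)}|\xi|^{a/(1+a)}+\Lambda r^{-a}$. As $r\le L$, we have $Y\lesssim M_\xi(1+r|\eta|)$. Since $\hat\Phi=e^{-r^2|\eta|^2/2}\hat h$, the Cauchy--Schwarz inequality yields
$$
J_0^2\lesssim\frac1{r|\xi|}\int|\hat h|^2\,du,\qquad J_1^2\lesssim\frac{M_\xi^2}{r|\xi|}\int|\hat h|^2\,du .
$$
We integrate in $\eta_0$ and interpolate between $L^2_t$ and $L^\infty_t$ to get
$$
\|\ell\hat\psi(\xi)\|^2_{L^{2q'}_tL^2_\eta}\lesssim M_\xi^{1/q}\,\frac{M_\xi}{r|\xi|}\,\|\hat h(\xi)\|^2=M_\xi^{1/q}\big(z_\xi+z_\xi^{1+a}\big)\|\hat h(\xi)\|^2 .
$$

For $\xi=0$, $\ell$ is constant on each line. Thus $\int\ell^2|\hat\psi|^2du\le\int|\hat\Phi|^2du$ and $\sup_u\ell^2|\hat\psi|^2\le\ell\int|\hat\Phi|^2du$, and the same norm is $\lesssim M_0^{1/q}\|\hat h(0)\|^2$.

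Finally, $M_\xi\lesssim L^3\la\xi\ra$ because $r\ge1/L$. The embedding $H^{3/(2q)}(\T^3;L^2_v)\subset L^{2q'}(\T^3;L^2_v)$ and Minkowski's inequality give
$$
\|\ell(D_v)\psi\|^2_{L^{2q'}(U;L^2_v)}\lesssim\sum_\xi\la\xi\ra^{3/q}\|\ell\hat\psi(\xi)\|^2_{L^{2q'}_tL^2_\eta},
$$
and the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:aver}}
Fix $\chi_1\in C_c^\infty(B_2)$ with $\one_{B_1}\le\chi_1\le1$, and let $\chi=\chi_1(v/L)$. By scaling, $\|\ell(D_v)(\chi\psi)\|_{L^2_v}\lesssim\|\ell(D_v)\psi\|_{L^2_v}$. Let $G=\Gamma_r*(g\one_{B_L})$, and let $h,\psi$ be as in Lemma \ref{lem:dual}. Since $\chi\psi\ge0$, $g|_{t=0}=0$ and $\psi|_{t=T'}=0$, we have, with integrals over $U\times\R^3$,
\begin{align*}
\int Gh\le\int\chi g\,(\Gamma_r*h)&=\int\chi\psi\,(\partial_tg+v\cdot\nabla_xg)+\int\chi g\,\ell(D_v)\psi\\
&\le\int\chi\psi\,\LL^\tau_Fg+\int\chi\psi\,S+\int\chi g\,\ell(D_v)\psi .
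\end{align*}
We use Lemma \ref{lem:bilinear} for the first term, $\ell\ge L^{\gamma/2}$ for the second and $\varpi\ge1$ for the third. By the Cauchy--Schwarz and H\"older inequalities,
$$
\Big(\int Gh\Big)^2\lesssim\UU\int_U\varpi\,\|\ell(D_v)\psi\|^2_{L^2_v}\le\UU\,\|\varpi\|_{L^q}\,\|\ell(D_v)\psi\|^2_{L^{2q'}(U;L^2_v)} .
$$
We insert the bound of Lemma \ref{lem:dual}. As $q\ge8$, the multiplier in that bound is a bounded function of $\xi$, so the resulting inequality extends to all nonnegative $h\in L^2$.

We apply it to $h=WG$, and we set $I=\int WG^2=\int Gh$. Then $\|\hat h(\xi)\|^2\le\mm I$ for each $\xi$, and $\sum_\xi\|\hat h(\xi)\|^2\le I$. Using the first bound for $|\xi|\le\mm^{-1/3}$ and the second one for the other frequencies, we obtain
$$
\sum_{\xi\ne0}|\xi|^{-p}\|\hat h(\xi)\|^2\lesssim\mm^{p/3}I,\qquad0\le p\le1 .
$$
With $p=\frac1{1+a}-\frac4q$ and $p=1-\frac4q$, this gives
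$$
I^2\lesssim\UU\,\|\varpi\|_{L^q}\,L^{3/q}\,\mm^{-4/(3q)}\big(\mm+z+z^{1+a}\big)\,I ,
$$
which implies the result. \qed

\section{The pointwise upper bound}\label{sec:bound}

\subsection{Main result on barriers}
We prove a version of Theorem \ref{main3} that can also be iterated in time.

\begin{prop}\label{prop:main}
Let $n>\frac32(\gamma+2s)$. There are $q=q(\gamma,s,n)<\infty$ and $k_0$ such that, given $k\ge k_0$, $T,K,\lambda_0>0$ and $\lambda\in\R$, one can find $R_0\ge1$ with the following property. Let $f$ be a smooth solution on $[0,T)$ satisfying \eqref{eq:hyp} and $\lambda+\nu_f\ge\lambda_0$. Let $R\ge R_0$ and
$$
\phi(t,v):=e^{\lambda t}\,R\,\la v/R\ra^{-k}.
$$
If $f_0\le\frac12\phi(0,\cdot)$, then $f\le\phi$ on $[0,T)$.
\end{prop}

Theorem \ref{main3} follows by taking $\lambda=\lambda_0=1$ and $R=\max(R_0,2\|\la v\ra^kf_0\|_{L^\infty})$.

The function $t\mapsto\sup_{x,v}f/\phi$ is continuous. We may therefore assume that
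\begin{equation}\label{eq:boot}
f\le\phi\quad\text{on }[0,T']\text{ for some }T'\in(0,T),
\end{equation}
and it suffices to prove that $f\le\frac34\phi$ on $[0,T']$.

Fix $a\in(s,1)$ such that $\varsigma:=n/3-\gamma/2-a>0$, and put $\gamma_0:=\min(\gamma,2s)$. The number $\eps\le\min(1/8,\gamma/4)$ will be chosen small, depending only on $\gamma,s,n$. We set
$$
k_0:=\max(k_1,10/\eps),\qquad q:=\frac{3168}{\eps\gamma_0},\qquad R_1:=R^{1+\eps},\qquad L:=R^{1+2\eps}.
$$
In this section, the constants in $\lesssim$ and the meaning of ``$R$ large'' may depend on the kernel and on $n,\eps,k,T,K,\lambda,\lambda_0$. They do not depend on $f$, $R$, $T'$ or on the parameters $\kappa$ and $\delta$ below. The notation $O(\eps)$ stands for a quantity bounded by $C\eps$, where $C$ depends only on $\gamma,s,n$. From \eqref{eq:boot} we get
\begin{equation}\label{eq:tail}
\rho\lesssim R^4,\qquad\int_{|w|>R_1}f(w)\,|w|^3\,dw\lesssim R^{1+k}R_1^{6-k}\le R^{-1}.
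\end{equation}

\subsection{The equation for the level sets}
For $\kappa\in[1/2,1]$ let $g=g_\kappa:=(f-\kappa\phi)_+$. This function is Lipschitz, vanishes at $t=0$ and satisfies $g\le\phi$. It has compact support, since $f$ decays faster than $\phi$. With $\zeta$ and $\Sigma$ from Lemma \ref{lem:barrier}, we define
$$
\Sigma_1:=\Sigma\cap\{|w|\le R_1\},\qquad V(t,x,v):=R^{2\eps}\int f(t,x,w)\,|v-w|^\gamma\,\one_{\Sigma_1}(v,w)\,dw .
$$
On $\Sigma_1$, for $R$ large,
\begin{equation}\label{eq:supp}
|v|\le R_1/\zeta\le L/4,\qquad|v-w|\le2R_1/\zeta\le L/2 .
\end{equation}

\begin{lem}\label{lem:level}
For $R$ large and for all sufficiently small $\tau>0$ (depending on $f$, $R$ and $T'$),
\begin{equation}\label{eq:sub}
\partial_tg+v\cdot\nabla_xg\le\LL^\tau_fg+\phi V\one_{g>0}\quad\text{a.e. in }U\times\R^3 .
\end{equation}
\end{lem}

\begin{proof}
On $\{g=0\}$ the left side vanishes almost everywhere and $\LL^\tau_fg\ge0$. On $\{g>0\}$ we write $f=g+\min(f,\kappa\phi)$ and use \eqref{eq:split}. Since $f\le2\kappa\phi$, Lemma \ref{lem:barrier} applies with the barrier $\kappa\phi$, and $c_0\nu_ff\le2c_0\nu_f\kappa\phi$. Thus
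\begin{align*}
\partial_tg+v\cdot\nabla_xg\le{}&\LL^\tau_fg+(\LL_f-\LL^\tau_f)f-\kappa(\lambda+\nu_f)\phi\\
&+C\phi\int f(w)\,|v-w|^\gamma(1+|w|/R)^{2s}\,\one_\Sigma\,dw .
\end{align*}
The third term is at most $-\lambda_0\phi/2$. The second term tends to zero with $\tau$, uniformly on the support of $g$, because $f$ is smooth. It is therefore at most $\lambda_0\phi/4$ for $\tau$ small.

On $\Sigma\setminus\Sigma_1$ we have $|v|\le|w|/\zeta$. By \eqref{eq:tail}, this part of the last term is at most $\lambda_0\phi/4$ for $R$ large. On $\Sigma_1$ we have $C(1+|w|/R)^{2s}\le R^{2\eps}$ for $R$ large, since $s<1$.
\end{proof}

From now on, integrals without a specified domain or variable are over $U\times\R^3$. We set $\DD(t,x):=\int f(w)D_w(g)\,dw$ and
$$
Z(\kappa):=\int\phi\,(V+\one_{B_L})\,g_\kappa,\qquad N(\kappa):=\int\phi^2\,(V+\one_{B_L})\,\one_{g_\kappa>0}.
$$
The function $Z$ is convex and Lipschitz, and $Z'=-N$ almost everywhere. We multiply \eqref{eq:sub} by $g$, use \eqref{eq:ident} and let $\tau\to0$. This gives
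\begin{equation}\label{eq:energy}
\sup_t\|g(t)\|^2_{L^2_{x,v}}+\int_U\DD\le4\int\phi Vg\le4N .
\end{equation}

We now apply Proposition \ref{prop:aver} with $F=f$ and $S=\phi V\one_{g>0}$. By \eqref{eq:tail}, $\varpi\lesssim1+\rho$. By \eqref{eq:supp}, $V\le R^{2\eps}\varpi L^\gamma$, so that $\UU\lesssim R^{2\eps}N$. Hence, with $r,W,\mm,z$ as in that proposition,
\begin{equation}\label{eq:aver}
\int_UW\,\|\Gamma_r*(g\one_{B_L})\|^2_{L^2_v}\lesssim R^{2\eps}(L/\mm)^{3/q}\big(\mm+z+z^{1+a}\big)\,N .
\end{equation}

\subsection{Estimates on the source term}
Since $g\le\phi$, we have $\int Vg^2\le N$. The heart of the proof is to improve this bound by a negative power of $R$, and also by a positive power of $N$.

\begin{lem}\label{lem:source}
If $\eps$ is small enough, the following estimates hold for $R$ large.
\begin{enumerate}[label=(\roman*),leftmargin=1.1cm]
\item For every measurable $E\subset U$, $\ \int_{E\times\R^3}Vg^2\lesssim R^{10}\,|E|^{\gamma_0/288}\,N$.
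\item $\int Vg^2\lesssim R^{k+5}\,N^{1+\gamma_0/576}$.
\item $\int Vg^2\lesssim R^{-\eps}\,N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\delta\in(0,1/8]$, $r_0\in(0,1]$ and $r=|v-w|$. We use Lemma \ref{lem:nash} where $r>r_0$, and we integrate against $f(w)\,dw$. At each $(t,x)$ we get
\begin{equation}\label{eq:basic}
\int Vg^2\,dv\lesssim R^{2\eps}\Big(\delta^{2s}\DD+\rho\,r_0^\gamma\,\|g\|^2_{L^2_v}+\delta^{-8}\mathcal A\Big),
\end{equation}
$$
\mathcal A:=\iint_{\Sigma_1\cap\{r>r_0\}}f(w)\,r^{\gamma-6}\Big(\int_{B(v,3\delta r)}g(y)\,dy\Big)^2dv\,dw .
$$
By \eqref{eq:supp}, all the balls $B(v,3\delta r)$ lie in $B_L$.

\smallskip\noindent\emph{Proof of (i).} Let $\bar g(t,x):=\int_{B_L}g\,dv$. If $r_0=\delta$, then $\mathcal A\lesssim\rho\,\delta^{-3}\bar g^2$. By \eqref{eq:tail} and \eqref{eq:energy},
\begin{equation}\label{eq:crude}
\int_{E\times\R^3}Vg^2\lesssim R^5\Big(\delta^{\gamma_0}N+\delta^{-11}\int_E\bar g^2\Big).
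\end{equation}
We claim that
\begin{equation}\label{eq:small}
\int_E\bar g^2\lesssim R^5\,|E|^{1/24}\,N .
\end{equation}
We have $\bar g^2\lesssim L^3\|\Gamma_L*(g\one_{B_L})\|^2_{L^2_v}\le L^3\|g\|^2_{L^2_v}$ and $L\le R^{5/4}$. By \eqref{eq:energy}, we may thus assume $0<|E|\le1$. Put $\mm=|E|^{1/2}$. The times at which the section of $E$ has measure larger than $\mm$ form a set of measure at most $\mm$. They contribute $\lesssim L^3\mm N$, by \eqref{eq:energy}. For the other times we use \eqref{eq:aver} with $r=L$, where $W$ is the indicator function of the remaining part of $E$. Here $z\le\mm^{1/6}$, because $\Lambda\le L^{1+a}$. As $q\ge36$, the contribution is $\lesssim L^{3+1/12}R^{2\eps}\mm^{1/12}N$. This proves \eqref{eq:small}.

For $0<|E|\le1$, (i) follows from \eqref{eq:crude} and \eqref{eq:small} with $\delta=|E|^{1/288}/8$. The other cases are trivial.

\smallskip\noindent\emph{Proof of (ii).} We may assume $0<N\le1$. On $B_L$ we have $\phi\gtrsim R^{-k}$, and therefore $\int_U\bar g\lesssim R^kN$. The set $E=\{\bar g>N^{1/2}\}$ then has measure $\lesssim R^kN^{1/2}$. By \eqref{eq:small},
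$$
\int_U\bar g^2\le N^{1/2}\int_U\bar g+\int_E\bar g^2\lesssim R^kN^{1+1/48}.
$$
We conclude by \eqref{eq:crude}, applied on $U$ with $\delta=N^{1/576}/8$.

\smallskip\noindent\emph{Proof of (iii).} Let $E=\{\rho>R^\eps\}$. By \eqref{eq:hyp}, $|E|\lesssim R^{-\eps q}$. By (i) and the choice of $q$, the contribution of $E$ is $\lesssim R^{-1}N$. Outside $E$ we use \eqref{eq:basic} with
$$
\delta=R^{-2\eps/s},\qquad r_0=R^{-4\eps/\gamma}\ge1/L .
$$
By \eqref{eq:energy}, the first two terms contribute $\lesssim R^{-\eps}N$. The factor in front of $\mathcal A$ is $R^{O(\eps)}$. We write $\mathcal A=\mathcal A_1+\mathcal A_2$, according to whether $|v|\le R/\zeta$ or $|v|>R/\zeta$.

In $\mathcal A_1$, \eqref{eq:supp} gives $3\delta r\le R$ for $R$ large, so the balls lie in $B_{2R/\zeta}$. There $f>\kappa\phi\gtrsim R$ wherever $g>0$. Hence the set $\{g>0\}\cap B_{2R/\zeta}$ has measure $\lesssim\rho/R$. The Cauchy--Schwarz inequality gives, outside $E$,
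$$
\mathcal A_1\lesssim\rho\,r_0^{-3}\,\frac\rho R\,\|g\|^2_{L^2_v}\le R^{-1+O(\eps)}\|g\|^2_{L^2_v}.
$$

In $\mathcal A_2$ we have $|w|\ge\zeta|v|>R$. Consider the radii $r_j=2^{-j}L$ which lie in $[r_0,L]$; their number is $\lesssim\log R$. If $r_j/2<r\le r_j$, then $r^{-3}\int_{B(v,3\delta r)}g\lesssim\Gamma_{r_j}*(g\one_{B_L})(v)$. Therefore
$$
\one_{E^c}\,\mathcal A_2\lesssim R^\eps\,W\sum_jr_j^\gamma\,\|\Gamma_{r_j}*(g\one_{B_L})\|^2_{L^2_v},\qquad W:=R^{-\eps}\,\one_{E^c}\int_{|w|>R}f\,dw .
$$
We have $0\le W\le1$. By the moment bound in \eqref{eq:hyp}, $\int W\,dx\le\mm:=R^{-n}$ for $R$ large. With this value of $\mm$,
$$
\Lambda\,\mm^{1/3}=R^{-\varsigma+O(\eps)},\qquad(L/\mm)^{3/q}=R^{O(\eps)}.
$$
Let $z_j$ be the value of $z$ for $r=r_j$. Since $\gamma<1$, $a<1$ and $n-\gamma\ge\varsigma$,
$$
r_j^\gamma\big(\mm+z_j+z_j^{1+a}\big)\le L^\gamma\mm+r_0^{-1}(\Lambda\mm^{1/3})^{1/(1+a)}+r_0^{-2}\Lambda\mm^{1/3}\lesssim R^{-\varsigma/2+O(\eps)} .
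$$
Then \eqref{eq:aver} yields $\int_{E^c}\mathcal A_2\lesssim R^{-\varsigma/2+O(\eps)}N$. Altogether,
$$
\int Vg^2\lesssim\big(R^{-\eps}+R^{-1+O(\eps)}+R^{-\varsigma/2+O(\eps)}\big)N .
$$
We now fix $\eps$, depending only on $\gamma,s,n$, so that the last two exponents are at most $-\eps$.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:main}}
Let $\Theta:=\min(R^{-\eps},R^{k+5}N^{\gamma_0/576})$, so that $\Theta\le1$ and $\int Vg^2\lesssim\Theta N$. By \eqref{eq:energy} and the Cauchy--Schwarz inequality,
$$
\int g^2\lesssim\int\phi Vg\le N^{1/2}\Big(\int Vg^2\Big)^{1/2}\lesssim\Theta^{1/2}N ,
$$
and then
$$
Z\le N^{1/2}\Big(\int Vg^2+\int g^2\Big)^{1/2}\lesssim\Theta^{1/4}N .
$$
We bound $\Theta$ by a geometric mean of its two entries, with a small weight on the second. We find $\vartheta\in(0,\eps/200)$, independent of $R$, such that
$$
Z(\kappa)\lesssim R^{-\eps/8}\,\big(-Z'(\kappa)\big)^{1+\vartheta}\quad\text{for a.e. }\kappa\in[1/2,1].
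$$
As long as $Z>0$, this implies $-\frac d{d\kappa}Z^{\vartheta/(1+\vartheta)}\gtrsim R^{\eps/16}$.

On the other hand, $g\le\phi\lesssim R$, and $V\lesssim R^{4+2\eps}L\,\one_{B_L}$. Hence $Z(1/2)\lesssim R^{12}$ and $Z(1/2)^{\vartheta/(1+\vartheta)}\lesssim R^{12\vartheta}$. Since $12\vartheta<\eps/16$, we get $Z(3/4)=0$ for $R$ large. By \eqref{eq:energy}, $g_{3/4}=0$, that is $f\le\frac34\phi$ on $[0,T']$. \qed

\section{Continuation and convergence to equilibrium}\label{sec:end}

\subsection{Known results}
We use the three results below, for $\gamma\in(0,1)$ and $\gamma+2s\le2$. The first two are stated in the literature for a function $b$ which is positive for all $\theta\in(0,\pi]$. This is no restriction. Indeed, $Q(f,f)$ only depends on $b(\cos\theta)+b(-\cos\theta)$, so we can move a small positive constant from $\theta<\pi/2$ to $\theta>\pi/2$.

\begin{theo}[{\cite[Theorem 1.2 and the comment following it]{HST}}]\label{theo:HST}
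Let $T<\infty$ and let $f\not\equiv0$ be a smooth solution on $[0,T)$ with $\sup_{t,x}\int(1+|v|^2)f\,dv<\infty$. For each $t_0\in(0,T)$ there are $c,C>0$ such that $f\ge c\,e^{-C|v|^2}$ on $[t_0,T)\times\T^3\times\R^3$.
\end{theo}

\begin{theo}[{\cite[Theorem 1.2 and Corollary 1.3]{IS}, \cite{DV}}]\label{theo:IS}
Let $f$ be a smooth solution on $(t_0,T)$, with $T\le\infty$. Assume that $\inf\rho>0$ and that $\rho$, $\int f|v|^2dv$ and $\int f\log f\,dv$ are bounded above. Then, for $t_1\in(t_0,T)$, all the functions $\la v\ra^j\partial f$ are bounded on $[t_1,T)\times\T^3\times\R^3$. If $T=\infty$, then $f$ converges in $L^1$, faster than any power of $t$, to the Maxwellian with the same mass, momentum and energy.
\end{theo}

\begin{theo}[{\cite[Theorem 1.1]{HTT}}]\label{theo:HTT}
Let $s<1/2$, $k>21/2+\gamma+22s$ and
$$
\|h\|_{\mathbf X}^2:=\sum_{j=0}^3\|\la v\ra^{k-2js}\nabla_x^jh\|^2_{L^2_{x,v}}.
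$$
If $f_0$ has the mass, momentum and energy of $\mu$ and $\|f_0-\mu\|_{\mathbf X}$ is small enough, there is a unique global solution for which $f-\mu$ is small in $L^\infty_t\mathbf X\cap L^2_t\mathbf Y^*$. It converges exponentially to $\mu$ in $\mathbf X$. Here $\mathbf Y^*$ is the dissipation space of \cite{HTT}, whose norm is bounded by a polynomially weighted Sobolev norm.
\end{theo}

\subsection{Proof of Theorem \ref{main1}}
We take $n=2$, which is allowed because $\gamma+2s<4/3$. By \eqref{eq:crit} and the conservation of energy, \eqref{eq:hyp} holds for some $K$. Theorem \ref{main3} gives $f\le C\la v\ra^{-k_0}$ on $[0,T)$, with $k_0>5$. In particular, the mass, energy and entropy densities are bounded above.

By Theorem \ref{theo:HST}, $\rho$ is bounded below on $[T/2,T)$. By Theorem \ref{theo:IS}, all the functions $\la v\ra^j\partial f$, including those with time derivatives, are bounded on $[3T/4,T)$. They therefore have uniform limits as $t\to T$. This defines a smooth solution on $[0,T]$, and the lower bound on $\rho$ persists at time $T$. \qed

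\subsection{Proof of Theorem \ref{main2}}
Let $\nu_0=\inf\nu_f$, $\lambda=-\nu_0/2$ and $\lambda_0=\nu_0/2$, and define $T$ by $e^{\lambda T}=1/2$. The bounds \eqref{eq:hyp} hold with $n=2$ and one constant $K$ on all the intervals $[jT,(j+1)T)$, $j\ge0$. Take $k=k_0$, and choose $R\ge R_0$ such that $f_0\le\frac12R\la v/R\ra^{-k}$.

Proposition \ref{prop:main} gives $f\le R\la v/R\ra^{-k}$ on $[0,T]$ and $f(T)\le\frac12R\la v/R\ra^{-k}$. We can thus repeat the argument on each interval with the same $R$, and $f\le R\la v/R\ra^{-k}$ for all times. The mass, energy and entropy densities are then uniformly bounded above. Moreover,
$$
\nu_0\le\nu_f(t,x,0)\le\rho^{1-\gamma/2}\Big(\int f|v|^2\,dv\Big)^{\gamma/2},
$$
so $\rho$ is uniformly bounded below.

Theorem \ref{theo:IS} now gives uniform bounds on all the functions $\la v\ra^j\partial f$, and convergence to $\mu$ in $L^1$ faster than any power of $t$. By interpolation, the same decay holds in all weighted Sobolev norms.

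If $s<1/2$, this decay shows that $f-\mu$ is as small as we wish in $L^\infty([t_0,\infty);\mathbf X)\cap L^2([t_0,\infty);\mathbf Y^*)$ for $t_0$ large. Hence, from time $t_0$ on, $f$ is the solution given by Theorem \ref{theo:HTT}, and it converges exponentially in $\mathbf X$. A last interpolation with the uniform bounds gives exponential decay in the norms of the statement. \qed

\end{document}
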